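\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{kstheorem}{Theorem (Kaloshin--Sorrentino)}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\am}{am}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{Im}

\title{On the local Birkhoff conjecture in the Hausdorff topology}
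\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
According to the Birkhoff conjecture, ellipses are the only integrable convex billiard tables. Kaloshin and Sorrentino proved this for tables that have integrable caustics of all rotation numbers $1/q$, $q\ge3$, are $C^1$-close to an ellipse, and satisfy a bound on $39$ derivatives. We show that near a non-circular ellipse no control of derivatives is needed: closeness in the Hausdorff distance suffices. The table only has to be $C^4$, and finitely many of the caustics may be missing. Near every ellipse, circles included, we also prove that the $H^4$ distance to the ellipses is comparable to a weighted sum of the sizes of the $1/q$ resonances, and we show that the exponent $4$ is sharp. As an application, we obtain a rigidity result with finitely many caustics and no closeness assumption.
\end{abstract}

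\maketitle

\section{Introduction}

A billiard describes a point that moves along straight lines in a planar domain and bounces off its boundary with equal angles. Since the motion depends only on the shape of the domain, one may ask how much of this shape is determined by a given dynamical property. We study this question for integrability.

Let us fix the terminology; see \cite{Tab} for background. A \emph{table} is a bounded convex domain $\Om\subset\R^2$ whose boundary is $C^2$ and has positive curvature. We describe it by its support function $h$, a function of the angle $\psi$ of the outer normal. For $k\ge2$, the boundary is $C^k$ exactly when $h$ is. The \emph{billiard map} reflects an oriented line at the point where it leaves $\Om$. It is an area-preserving twist map of the cylinder of lines that meet $\Om$.

\subsection{Integrable billiards and the Birkhoff conjecture}

In a disc, each orbit stays tangent to a concentric circle. In an ellipse, each orbit that misses the segment between the foci stays tangent to a confocal ellipse. The Birkhoff conjecture, first printed by Poritsky \cite{Po}, asserts that no other table has a foliation of this kind.

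\begin{definition}
A \emph{caustic} is the boundary of a compact convex subset of $\Om$ whose supporting lines are reflected into supporting lines. These lines, oriented counterclockwise, form an invariant curve of the billiard map. We speak of an \emph{integrable $1/q$-caustic} if this curve has rotation number $1/q$ and consists of periodic points.
\end{definition}

Our starting point is the following result from \cite{KS}. The case of small eccentricity is due to Avila, De Simoi and Kaloshin \cite{ADK}.

\begin{kstheorem}
For every ellipse $\E_0$ and every $K>0$ there is $\e>0$ such that a table with integrable $1/q$-caustics for all $q\ge3$ is an ellipse, provided that it is within distance $K$ of $\E_0$ in $C^{39}$ and within distance $\e$ in $C^1$.
\end{kstheorem}

Later local results changed the family of caustics. Huang, Kaloshin and Sorrentino \cite{HKS} and Koval \cite{Koval} used caustics near the boundary. Koval needs the rotation numbers $1/q$ with $q$ large and finitely many others, a $C^{39}$ bound, and an eccentricity outside a locally finite set. Huang \cite{Huang} treated every non-circular ellipse, using infinitely many caustics with rotation numbers in an arbitrary interval and an $H^r$ bound with $r>11/2$. In all these results the neighbourhood depends on a bound for high derivatives of the table.

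The known global results use other families of caustics. Bialy \cite{Bialy} assumes that the whole phase space is foliated. Bialy and Mironov \cite{BM22} assume central symmetry and a foliation up to rotation number $1/4$. Innami \cite{Innami} assumes caustics whose rotation numbers tend to $1/2$. Recent preprints of OpenAI \cite{OAI1,OAI2} prove the conjecture for $C^\infty$ tables with a continuous foliation near the boundary. None of these applies to the discrete family of $1/q$-caustics.

Our main result removes every bound on derivatives from the theorem of Kaloshin and Sorrentino.

\begin{maintheorem}
Let $\E_0$ be an ellipse which is not a circle, and let $q_0\ge3$. There is an integer $N=N(\E_0,q_0)$ such that a table $\Om$ at Hausdorff distance less than $1/N$ from $\E_0$ is an ellipse in each of the following cases:
\begin{itemize}
\item[(i)] $\partial\Om$ is $C^4$ and $\Om$ has integrable $1/q$-caustics for all $q\ge q_0$;
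\item[(ii)] $\partial\Om$ is $C^N$ and $\Om$ has integrable $1/q$-caustics for $q_0\le q\le N$.
\end{itemize}
\end{maintheorem}

Our second result is quantitative and includes the circle. For $P\in\partial\Om$, let $L_q(P)$ be the largest perimeter of an inscribed convex $q$-gon with a vertex at $P$, and put
\[
\Delta_q=\Delta_q(\Om)=\max L_q-\min L_q .
\]
This number vanishes if $\Om$ has an integrable $1/q$-caustic. The variance of $L_q$ was proposed as a measure of non-integrability in \cite[Appendix F]{KS}. Below, $W^{4,1}$ and $H^4$ are the spaces of functions with four derivatives in $L^1$ and in $L^2$.

\begin{theorem}[Stability]\label{thm:stab}
Let $\E_0$ be an ellipse and $q_0\ge3$, with $q_0=3$ if $\E_0$ is a circle. There are $\e,C>0$ with the following property. If $\|h-h_{\E_0}\|_{W^{4,1}}<\e$ and $\E$ is an ellipse minimizing $\|h-h_\E\|_{L^2}$, then
\[
C^{-1}\|h-h_\E\|_{H^4}\le\Big(\sum_{q\ge q_0}q^8\Delta_q^2\Big)^{1/2}\le C\|h-h_\E\|_{H^4},
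\]
the value $+\infty$ being allowed.
\end{theorem}

By interpolation, Theorem \ref{thm:stab} contains the theorem of Kaloshin and Sorrentino for all eccentricities. No derivative is lost in the estimate, and its exponent is sharp.

\begin{proposition}\label{prop:sharp}
Let $3\le s<4$. There are smooth tables $\Om_n$ with $h_n\to1$ in $H^s$ and
\[
\sum_{q\ge3}q^{2s}\Delta_q(\Om_n)^2=o\Big(\inf_{\E\ \mathrm{ellipse}}\|h_n-h_\E\|_{H^s}^2\Big).
\]
\end{proposition}

Case (i) of the Main Theorem is reduced to case (ii) by a regularity theorem that needs no closeness.

\begin{theorem}[Regularity]\label{thm:reg}
If a table has $h\in W^{4,1}$ and $\Delta_q=O(q^{-r})$ for every $r$, then it is $C^\infty$.
\end{theorem}

\begin{remark}
Two natural statements are not proved here. The first is the global one, that every table with integrable $1/q$-caustics for all $q\ge3$ is an ellipse. The second is the Main Theorem at the circle, where we still need closeness in $W^{4,1}$ and $q_0=3$.
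\end{remark}

\subsection{An application to global rigidity}

The Hausdorff topology has many compact sets. This allows us to trade the closeness assumption for a single additional caustic. Call the ratio of the diameter of a table to its minimal width its \emph{aspect ratio}.

\begin{corollary}
Let $1<R_1<R_2$ and $q_0\ge3$. There is $N$ such that a $C^N$ table with aspect ratio in $[R_1,R_2]$ is an ellipse if it has integrable $1/q$-caustics for $q_0\le q\le N$ and one caustic of rotation number greater than $\frac12-\frac1N$.
\end{corollary}

\begin{proof}
We combine the Main Theorem with the idea of Arnold and Bialy's proof \cite{AB} of Innami's theorem. Suppose that $\Om_n$ is a counterexample for $N=n$, of diameter $1$ and containing the origin. Let $\mathcal C_n$ be the convex set bounded by its additional caustic. Along a subsequence, $\Om_n$ and $\mathcal C_n$ converge to convex sets $\Om_\infty$ and $\mathcal C_\infty$, and $\Om_\infty$ has interior points.

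If $\mathcal C_n$ contains a disc of radius $r$, each reflection turns its supporting lines by at most $\pi-2\arcsin r$. Since the rotation numbers tend to $1/2$, the set $\mathcal C_\infty$ is a segment $[F_1,F_2]$, possibly a point. By the string property of caustics \cite{Tab}, the perimeter of the convex hull of $\mathcal C_n\cup\{P\}$ does not depend on $P\in\partial\Om_n$. Hence $|PF_1|+|PF_2|$ is constant on $\partial\Om_\infty$. So $\Om_\infty$ is an ellipse, and it is not a circle because $R_1>1$. This contradicts case (ii) of the Main Theorem.
\end{proof}

\subsection{Organization of the article}

Sections \ref{sec:not} and \ref{sec:aa} fix the notation and recall the elliptic billiard. Section \ref{sec:out} outlines the proof and describes Sections \ref{sec:pres}--\ref{sec:proof}. Appendix \ref{app:tech} contains the technical estimates for large $q$, and Appendix \ref{app:sharp} proves Proposition \ref{prop:sharp}.

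\section{Notation and setting}\label{sec:not}

We write $\T=\R/2\pi\Z$, $\hat f(n)=\frac1{2\pi}\int_\T f(x)e^{-inx}dx$ and $\osc f=\max f-\min f$. Let $n_\psi=(\cos\psi,\sin\psi)$. The boundary point with outer normal $n_\psi$ is $hn_\psi+h'n_{\psi+\pi/2}$, and the radius of curvature there is $\rho=h+h''$. The Hausdorff distance of two tables is the $C^0$ distance of their support functions.

The \emph{Lazutkin parameter} $x$ is defined by $dx=(\rho/c)^{1/3}d\psi$, where the constant $c$ gives $x$ the period $2\pi$ \cite{Laz}. We take $x=0$ at $\psi=-\pi/2$.

\subsection{Billiard polygons}

Let the sides of a convex billiard $q$-gon have normal angles $\alpha_0<\dots<\alpha_q=\alpha_0+2\pi$. Its vertices have normal angles $\psi_j=(\alpha_j+\alpha_{j+1})/2$, and its reflection angles are $\vt_j=(\alpha_{j+1}-\alpha_j)/2$. By \cite{BM17}, these polygons correspond to the critical points of
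\begin{equation}\label{eq:S}
S_h(\alpha_0,\dots,\alpha_{q-1})=\sum_{j=0}^{q-1}2h(\psi_j)\sin\vt_j .
\end{equation}

We use two standard facts of Aubry--Mather theory \cite{Bangert,MF}. Orbits on an invariant graph are action-minimizing. A $q$-periodic minimizing orbit of rotation number $1/q$ has the largest perimeter among inscribed convex $q$-gons. Consequently, the orbits tangent to an integrable $1/q$-caustic are $q$-gons of maximal perimeter, one through each boundary point, and $\Delta_q=0$.

\subsection{The family of ellipses}

The support functions of ellipses,
\[
\langle p,n_\psi\rangle+\sqrt{A_0+A_1\cos2\psi+A_2\sin2\psi},
\]
form a smooth five-dimensional manifold. We denote its tangent space at $\E$ by $\mathcal T_\E$ and call its elements \emph{elliptic motions}. If $\Om$ is Hausdorff close to $\E_0$, then some ellipse $\E$ minimizes $\|h-h_\E\|_{L^2}$. This \emph{nearest ellipse} is close to $\E_0$, and $h-h_\E\perp\mathcal T_\E$ in $L^2$.

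\section{Action-angle coordinates of elliptic billiards}\label{sec:aa}

Let $\E_0$ have semi-axes $a>b$ and eccentricity $e_0$. Parametrize it by $(a\sin\varphi,-b\cos\varphi)$ and put
\[
D=a^2\cos^2\varphi+b^2\sin^2\varphi .
\]
We use the standard notation $F,K,K',\am,\sn,\cn,\dn$ for elliptic integrals and Jacobi functions \cite{Akh}. For $0<\lambda<b$, let $C_\lambda$ be the confocal ellipse with semi-axes $\sqrt{a^2-\lambda^2}$ and $\sqrt{b^2-\lambda^2}$, and set
\[
k^2=\frac{a^2-b^2}{a^2-\lambda^2},\qquad \delta_\lambda=2F\big(\arcsin(\lambda/b),k\big).
\]
The following facts are classical; see \cite{CF} and \cite[Section 2]{Huang}. In the variable $t$ given by $\varphi=\am(t,k)$, the billiard tangent to $C_\lambda$ acts by $t\mapsto t+\delta_\lambda$. Its reflection angle satisfies
\begin{equation}\label{eq:joach}
\sin\vt=\lambda/\sqrt D .
\end{equation}
The rotation number $\omega=\delta_\lambda/4K(k)$ increases from $0$ to $1/2$ with $\lambda$.

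We write $\lambda_q$ for the value with $\omega=1/q$, and call the corresponding orbits \emph{Poncelet $q$-gons}. They are the only billiard $q$-gons of rotation number $1/q$, hence the only inscribed convex $q$-gons of maximal perimeter. For a circle, the Poncelet $q$-gons are the regular ones.

The Lazutkin parameter of $\E_0$ is $x=\pi F(\varphi,e_0)/2K(e_0)$. The angle variable $\xi=\pi t/2K(k)$, as a function of $x$ and $\omega$, satisfies
\begin{equation}\label{eq:xi}
\xi(0,\omega)=0,\qquad \partial_x\xi=c(\omega)\,(1-\lambda^2/D)^{-1/2}.
\end{equation}
Near $\lambda=0$ the function $\omega(\lambda)$ is odd and holomorphic, with $\omega'(0)>0$. So $\lambda^2$ and $c(\omega)$ are even holomorphic functions of $\omega$ near $0$, with $c(0)=1$. In particular, $\xi_q=\xi(\cdot,1/q)$ satisfies $\xi_q(x)=x+O(q^{-2})$. Also, $\xi_q$ commutes with the symmetries $x\mapsto-x$ and $x\mapsto x+\pi$.

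\section{Outline of the proof}\label{sec:out}

Suppose that non-elliptic tables $\Om_n$ with more and more integrable caustics converge to $\E_0$. Let $g_n$ be the difference between the support functions of $\Om_n$ and of its nearest ellipse. We want to normalize $g_n$ and pass to a non-zero solution of the linearized problem.

\smallskip\noindent\textbf{Step 1} (\emph{Curvature}). One convex caustic upgrades Hausdorff convergence to $C^2$ convergence. Differentiating the closing condition then gives a linear relation between the highest derivatives of $g_n$ at the vertices of each polygon (Section \ref{sec:pres}).

\smallskip\noindent\textbf{Step 2} (\emph{Linear rigidity}). The linearized problem is solved only by elliptic motions (Section \ref{sec:lin}).

\smallskip\noindent\textbf{Step 3} (\emph{A priori estimate}). In the relation of Step 1 for the $r$-th derivatives, the velocities of the vertices appear to the power $r$. If the normalized $g_n$ were not compact, letting $r\to\infty$ would give a function whose weighted maximum on every Poncelet polygon is attained twice. No such function exists (Section \ref{sec:max}). This step replaces the bound on derivatives, and it is the one that fails for the circle.

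\smallskip\noindent\textbf{Step 4} (\emph{Large periods}). For large $q$, the function $L_q$ controls the $q$-th Fourier coefficient of the curvature (Section \ref{sec:large}). This gives Theorem \ref{thm:reg}, and also the compactness needed for Theorem \ref{thm:stab}. The proofs are completed in Section \ref{sec:proof}.

\section{Preservation of rational caustics}\label{sec:pres}

In this section $\E_0$ is any ellipse. We begin with two elementary estimates. The second is a version of the first-order condition in \cite{PR,ADK}.

\begin{lemma}\label{lem:crude}
If $\Om$ and an ellipse $\E$ are Hausdorff close to $\E_0$, then $\Delta_q(\Om)\le C\|h-h_\E\|_{C^0}$, with $C$ independent of $q$.
\end{lemma}

\begin{proof}
Centre $\E$ at the origin, and let $\ell$ be the perimeter of its Poncelet $q$-gons. We have $(1-t)\E\subset\Om\subset(1+t)\E$ with $t=C\|h-h_\E\|_{C^0}$. Projecting the vertices of a convex polygon outwards from an interior point does not decrease the perimeter of their convex hull. Hence $(1-t)\ell\le L_q\le(1+t)\ell$ on $\partial\Om$.
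\end{proof}

\begin{lemma}\label{lem:var}
Let $h_n=h_{\E_n}+g_n$, where the ellipses $\E_n$ tend to $\E_0$. Suppose that $\e_n\to0$, that $g_n/\e_n\to g$ in $C^1$, and that $\Delta_q(\Om_n)=o(\e_n)$. Then
\begin{equation}\label{eq:lin}
\sum_jg(\psi_j)\sin\vt_j\quad\text{is the same for all Poncelet $q$-gons of $\E_0$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $P_n$ and $\bar P_n$ be the perimeters of inscribed polygons in $\Om_n$ and $\E_n$, as functions of the normal angles $\psi_0,\dots,\psi_{q-1}$ of the vertices. Fix $\psi_0$. The maximizers of both functions converge to the Poncelet polygon of $\E_0$ through $\psi_0$. The difference $\max P_n-\max\bar P_n$ lies between the values of $P_n-\bar P_n$ at these two maximizers.

At a billiard polygon, tangential displacements of the vertices do not change the perimeter to first order. Both values are therefore $2\e_n\sum_jg(\psi_j)\sin\vt_j+o(\e_n)$. Now $\max\bar P_n$ does not depend on $\psi_0$, and $\max P_n$ varies with $\psi_0$ by $o(\e_n)$.
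\end{proof}

The next lemma rests on the mirror equation, which was used to compare caustics and curvature in \cite{GK}.

\begin{lemma}\label{lem:C2}
Fix $q\ge3$. Let tables $\Om_n$ with integrable $1/q$-caustics converge to $\E_0$ in the Hausdorff distance. Then the $q$-gons tangent to these caustics converge uniformly to the Poncelet $q$-gons, and $h_n\to h_{\E_0}$ in $C^2$.
\end{lemma}

\begin{proof}
The maximal perimeter of inscribed $q$-gons is continuous in the Hausdorff distance. So every limit of our polygons is a maximal polygon of $\E_0$, that is, a Poncelet polygon. It follows that the support functions $H_n$ of the caustics and the reflection angles $\vt_n(\psi)$ converge uniformly to those of $\E_0$. By convexity, support functions with a $C^1$ limit converge uniformly together with their one-sided derivatives. This applies to $h_n$ and to $H_n$.

Omit the index $n$. The two supporting lines of the caustic through a boundary point give
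\[
H(\psi\pm\vt)=h\cos\vt\pm h'\sin\vt .
\]
Both maps $\psi\mapsto\psi\pm\vt(\psi)$ are strictly increasing. So $\vt$ is Lipschitz, and we may differentiate at almost every $\psi$. We get $(1\pm\vt')\,l_\pm=\rho\sin\vt$, where
\[
l_\pm=\pm H'(\psi\pm\vt)\mp h'\cos\vt+h\sin\vt
\]
are the distances from the boundary point to the points of tangency. Hence
\[
\frac1{l_+}+\frac1{l_-}=\frac2{\rho\sin\vt}\qquad\text{almost everywhere.}
\]
The functions $l_\pm$ and $\sin\vt$ converge uniformly to positive limits. Since $\rho_n$ is continuous, it converges uniformly as well.
\end{proof}

We parametrize the polygons by $\alpha_0$ and denote $d/d\alpha_0$ by a dot. The symbols $\psi_j,\vt_j$ refer to $\E_0$ in the next statement, and $\psi_j^n$ refers to $\Om_n$.

\begin{lemma}\label{lem:top}
In the setting of Lemma \ref{lem:C2}, let $\Om_n$ be of class $C^n$. Write $h_n=h_{\E_n}+g_n$ with ellipses $\E_n\to\E_0$. Fix $r\ge2$, and put $\e_n=\|g_n\|_{C^2}$ and $M_n=\|g_n^{(r+2)}\|_{C^0}$. If $0<\e_n=o(M_n)$, then, uniformly in $\alpha_0$,
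\begin{equation}\label{eq:top}
\sum_j\sin\vt_j\ \dot\psi_j^{\,r+2}\ g_n^{(r+2)}(\psi_j^n)=o(M_n).
\end{equation}
\end{lemma}

\begin{proof}
\emph{The closing condition.} The Hessian $\mathbf H$ of \eqref{eq:S} is a smooth function of
\[
Y=\big(\alpha_j,h(\psi_j),h'(\psi_j)\big)_j\qquad\text{and}\qquad R=\big(h''(\psi_j)\big)_j .
\]
It is cyclic tridiagonal, with off-diagonal entries $c_j=\frac12\rho(\psi_j)\sin\vt_j>0$. Along the Poncelet family of $\E_0$ it has the positive null vector $\dot\alpha$, so
\[
\langle\mathbf Hy,y\rangle=-\sum_jc_j\dot\alpha_j\dot\alpha_{j+1}\Big(\frac{y_{j+1}}{\dot\alpha_{j+1}}-\frac{y_j}{\dot\alpha_j}\Big)^2 .
\]
Thus $\mathbf H$ is negative definite on $\{y_0=0\}$, and this persists for nearby $(Y,R)$. Let $V(Y,R)$ be the unique vector with $V_0=1$ and $(\mathbf HV)_j=0$ for $j\ne0$, and let $\Phi=\langle\mathbf HV,V\rangle$. Then
\begin{equation}\label{eq:PhiR}
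\partial\Phi/\partial R_j=\langle(\partial\mathbf H/\partial R_j)V,V\rangle=2\sin\vt_j\Big(\frac{V_j+V_{j+1}}2\Big)^2 .
\end{equation}

By Lemma \ref{lem:C2} and the implicit function theorem, for large $n$ the polygons of $\Om_n$ depend on $\alpha_0$ in a $C^{n-1}$ way. They are critical points of $S_{h_n}$, so $\mathbf H\dot\alpha=0$ and $\dot\alpha=V$. Their data $(Y,R)$ therefore satisfy
\begin{equation}\label{eq:system}
\dot Y=\mathcal V(Y,R),\qquad\Phi(Y,R)=0,
\end{equation}
with a smooth map $\mathcal V$ independent of $n$. The data $(\bar Y,\bar R)$ of $\E_n$ satisfy the same equations, and all their derivatives are bounded.

\emph{Interpolation.} Consider the collection of periodic functions
\[
\mathbf g=\big(g_n'',\ Y-\bar Y,\ \dot Y-\dot{\bar Y},\ R-\bar R\big).
\]
The definiteness of $\mathbf H$ gives $Y-\bar Y=O(\e_n)$. Then the definition of $R$ and \eqref{eq:system} give $\|\mathbf g\|_{C^0}=O(\e_n)$. Let $N_n=\|\mathbf g^{(r)}\|_{C^0}\ge M_n$. By the Landau--Kolmogorov inequality,
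\[
\|\mathbf g^{(i)}\|_{C^0}\le C\e_n^{1-i/r}N_n^{i/r}\qquad(0\le i\le r).
\]
Since $\e_n\to0$ and $\e_n=o(N_n)$, every non-empty product of derivatives of components of $\mathbf g$, of total order at most $r$, is $o(N_n)$, unless it is a single derivative of order $r$. In particular,
\[
(Y-\bar Y)^{(r)}=(\dot Y-\dot{\bar Y})^{(r-1)}=o(N_n).
\]

Now differentiate $r$ times the identity
\[
R_j-\bar R_j=g_n''(\psi^n_j)+h_{\E_n}''(\psi^n_j)-h_{\E_n}''(\bar\psi_j),
\]
and the differences of the equations \eqref{eq:system} for $\Om_n$ and for $\E_n$. Fa\`a di Bruno's formula gives
\begin{align*}
(R_j-\bar R_j)^{(r)}&=g_n^{(r+2)}(\psi_j^n)\,\dot\psi_j^{\,r}+o(N_n),\\
(\dot Y-\dot{\bar Y})^{(r)}&=\partial_R\mathcal V\,(R-\bar R)^{(r)}+o(N_n),\\
0&=\partial_R\Phi\,(R-\bar R)^{(r)}+o(N_n),
\end{align*}
where the coefficients may be evaluated for $\E_0$. The first two lines show that $N_n=O(M_n)$. The first and the third, with \eqref{eq:PhiR}, give \eqref{eq:top}.
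\end{proof}

\section{Elliptic motions}\label{sec:lin}

\begin{proposition}\label{prop:lin}
Let $\E_0$ be an ellipse and $q_0\ge3$, with $q_0=3$ if $\E_0$ is a circle. A continuous real function $g$ that satisfies \eqref{eq:lin} for all $q\ge q_0$ belongs to $\mathcal T_{\E_0}$.
\end{proposition}

Complex singularities were brought to this problem in \cite{PR,KS}. The use of a Volterra equation and of local involutions follows Huang \cite{Huang}, who works with an interval of rotation numbers. Here only the numbers $1/q$ are available. We do not use the basis property of \cite{KS}.

\begin{proof}
By Lemma \ref{lem:var}, applied to families of ellipses, every elliptic motion satisfies \eqref{eq:lin}. So it suffices to show that the solutions lie in a space of dimension five. For a circle, \eqref{eq:lin} gives $\hat g(q)=0$ for all $q\ge3$, and we are done.

Let $a>b$ and $\mu=g/\sqrt D$. By \eqref{eq:joach}, the sum of $\mu$ over the vertices of a Poncelet $q$-gon depends only on $q$. We shall prove that $D\mu$ is a trigonometric polynomial in $\varphi$ of degree at most two.

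\smallskip\noindent\emph{Step 1: analytic continuation.}
Regard $\mu$ and $D=a^2\dn^2(2K(e_0)x/\pi,e_0)$ as functions of $x$. Put $\sigma=\pi K'(e_0)/2K(e_0)$ and
\[
\mathcal X=\C\setminus\{x:\ \operatorname{Re}x\in\tfrac\pi2+\pi\Z,\ |\im x|\ge\sigma\}.
\]
The function $1/D$ is holomorphic on the simply connected domain $\mathcal X$ and has double poles at the tips of the slits. By \eqref{eq:xi}, locally uniformly in $y\in\mathcal X$, the function
\[
\Gamma(y,\nu)=e^{-i\nu(\xi(y,1/\nu)-y)}\,\partial_y\xi(y,1/\nu)-1
\]
is holomorphic for large $|\nu|$ and is $O(1/\nu)$.

In the angle $\xi_q$, the function $\mu$ has no Fourier modes of order $\pm q$. Thus, for a large integer $N$,
\[
\int_0^{2\pi}\mu(y)\big(1+\Gamma(y,n)\big)e^{-iny}dy=0\qquad(|n|\ge N).
\]
Equivalently, $\mu(x)+\frac1{2\pi}\int_0^{2\pi}\mathcal K(x-y,y)\mu(y)\,dy$ is a trigonometric polynomial, where $\mathcal K(t,y)=\sum_{|n|\ge N}\Gamma(y,n)e^{int}$. For $0<t<2\pi$, the residue theorem and Jordan's lemma give
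\[
\mathcal K(t,y)=\mathcal K_0(t,y):=-\oint_{|\nu|=N-1/2}\Gamma(y,\nu)\frac{e^{i\nu t}}{e^{2\pi i\nu}-1}\,d\nu ,
\]
and $\mathcal K_0$ is entire in $t$. For $-2\pi<t<0$ we have $\mathcal K(t,y)=\mathcal K_0(t+2\pi,y)$. Splitting the integral at $y=x$, we obtain on $[0,2\pi]$
\begin{equation}\label{eq:volt}
\mu(x)+\int_0^xU(x-y,y)\mu(y)\,dy=\text{an entire function of }x,
\end{equation}
where
\[
U(t,y)=\frac{\mathcal K_0(t,y)-\mathcal K_0(t+2\pi,y)}{2\pi}=\frac1{2\pi}\oint\Gamma(y,\nu)e^{i\nu t}d\nu .
\]
The last integral may be taken over any large circle, so $U$ is holomorphic on $\C\times\mathcal X$. By Picard iteration, \eqref{eq:volt} has a holomorphic solution on $\mathcal X$, which agrees with $\mu$ on $[0,2\pi]$. The base point $0$ may be replaced by any real number. Hence $\mu$ is real analytic and extends holomorphically to $\mathcal X$.

Let $x_*$ be a tip, let $y$ be near $x_*$ with $|\im y|\le\sigma$, and put $\ell=|y-x_*|$. If $|\omega|/\ell$ is small, then \eqref{eq:xi} gives $|\partial_y\xi-1|\le C|\omega|^2/\ell^2$ and $|\xi-y|\le C|\omega|^2/\ell$. Integrating over a circle $|\nu|=C/\ell$, we find
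\[
|U(t,y)|\le C\ell^{-1}e^{C|t|/\ell}.
\]
In \eqref{eq:volt}, choose a path that ends with a segment pointing towards $x_*$. On this segment $|x-y|\le\ell$, so Gronwall's lemma gives
\begin{equation}\label{eq:growth}
|\mu(x)|\le C|x-x_*|^{-C}\qquad(|\im x|\le\sigma,\ x\text{ near }x_*).
\end{equation}

\smallskip\noindent\emph{Step 2: a relation between two vertices.}
We pass to the variable $z=e^{i\varphi}$. For a modulus $k$, the function $z_k=\cn+i\sn$ maps the cylinder $\{0<\im t<K'\}/4K\Z$ conformally onto the unit disc minus the segment $[-ir_k,ir_k]$, where $r_k=k/(1+\sqrt{1-k^2})$. On the upper boundary,
\begin{equation}\label{eq:topline}
z_k(\tau+iK')=\frac{ik\sn\tau}{1+\dn\tau},\qquad D=a^2-\frac{a^2-\lambda^2}{\sn^2\tau}.
\end{equation}
Put $z_*=ir_{e_0}$ and $I=[-z_*,z_*]$. The points $\pm z_*$ are the zeros of $D$ in the disc, and they are simple. By Step 1, $\mu$ is holomorphic on the disc minus $I$ and continues across the interior of $I$ from either side. By \eqref{eq:growth}, it grows at most polynomially at $\pm z_*$.

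Let $q\ge q_0$ be odd, $\lambda=\lambda_q$ and $\delta=\delta_\lambda=4K/q$. Since $k>e_0$, the function $\mu\circ z_k$ is holomorphic for $0<\im t<K'$, and $\sum_j\mu(z_k(t+j\delta))$ is constant there. The function $\mu\circ z_k$ continues across the upper boundary except where $D=0$.

From $\sn(\delta/2)=\lambda/b$ we get $\sn^2(K-\delta/2)=1-\lambda^2/a^2$. So by \eqref{eq:topline} the exceptional points are $\tau=K\pm\delta/2$, above $z_*$, and $\tau=3K\pm\delta/2$, above $-z_*$. As $q$ is odd, the two pairs belong to different orbits.

Put $\zeta(s)=z_k(K+iK'-\delta/2+s)$. Then $s$ is a local coordinate at $z_*$, in which $I$ is given by $s\le0$. The function $z_k$ is even about $K+iK'$, so the next vertex is $\zeta(-s)$. All other vertices are regular points. Therefore
\begin{equation}\label{eq:two}
\mu(\zeta(s))+\mu(\zeta(-s))=R_q(s)\qquad(\im s<0),
\end{equation}
with $R_q$ holomorphic near $0$.

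Let $\iota_q$ be the local involution $\zeta(s)\mapsto\zeta(-s)$. We compute it in the local coordinate $D$. We have
\[
\Big(\frac{dD}{dt}\Big)^2=P(D):=\frac{4(a^2-D)(D-b^2)(D-\lambda^2)}{a^2-\lambda^2},
\]
and therefore
\[
\iota_q(D)=-D+\beta_qD^2+O(D^3),\qquad\beta_q=\frac{P'(0)}{2P(0)}=-\frac12\Big(\frac1{a^2}+\frac1{b^2}+\frac1{\lambda_q^2}\Big).
\]
Fix two different odd numbers $q,q'\ge q_0$ and let $\iota=\iota_q\circ\iota_{q'}$. Then $\iota(D)=D+\beta D^2+O(D^3)$ with $\beta\ne0$. Hence
\begin{equation}\label{eq:order}
\text{if a meromorphic germ $f$ has order $n\ne0$, then $f\circ\iota-f$ has order $n+1$.}
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.}
Apply \eqref{eq:two} at $s$ and at $-s$. It shows that the jump $J$ of $\mu$ across $I$ equals $R_q(s)-R_q(-s)$ for small $s<0$. So $J$ extends holomorphically to $z_*$, vanishes there, and is odd under both $\iota_q$ and $\iota_{q'}$. Then $J\circ\iota=J$, and \eqref{eq:order} forces $J=0$ near $z_*$. The jump is analytic along the interior of $I$, so it vanishes identically.

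Thus $\pm z_*$ are isolated singularities of $\mu$, and by \eqref{eq:growth} they are at worst poles. By \eqref{eq:two}, $\mu\circ\iota-\mu$ is holomorphic at $z_*$. So by \eqref{eq:order} the pole is at most simple. The same argument applies at $-z_*$.

Consequently, $D\mu$ is holomorphic in the disc except for a pole of order at most two at $0$. Since it is real on the unit circle, it is a trigonometric polynomial of degree at most two.
\end{proof}

\section{Maxima along Poncelet polygons}\label{sec:max}

Let $\E_0$ be non-circular, and put
\[
f_q=\tfrac12\log(1-\lambda_q^2/D).
\]
By \eqref{eq:xi}, when a Poncelet $q$-gon moves, the velocities of its vertices in the parameter $x$ are proportional to $e^{f_q}$.

\begin{proposition}\label{prop:max}
Let $q_0\ge3$, and let $w:\T\to[-\infty,\infty)$ be upper semicontinuous and not identically $-\infty$. Then there are an odd $q\ge q_0$ and a Poncelet $q$-gon on whose vertices $w+f_q$ attains its maximum exactly once.
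\end{proposition}

\begin{proof}
Suppose not, and write $w_q=w+f_q$. In this proof $q,p,p'$ are odd and at least $q_0$. For every point $x$ there is another vertex of its $q$-gon at which $w_q$ is at least $w_q(x)$. This property persists if we replace $w$ by the maximum of its images under the four symmetries of $\E_0$. So we may assume that $w$ is symmetric.

Multiply $x$ and $\xi_q$ by $2/\pi$. Then $[0,1]$ is a quarter of the ellipse, on which $D$ is strictly decreasing. Call $x\in[0,1]$ a \emph{$q$-wall} if $q\xi_q(x)\in\Z$. Since $q$ is odd, a Poncelet $q$-gon has no antipodal vertices. Hence another vertex of the $q$-gon of $x$ can be a symmetric image of $x$ only if $x$ is a $q$-wall different from $0$ and $1$. Folding the ellipse onto $[0,1]$, we obtain the following property.

\begin{itemize}
\item[(P)] If $x$ is not a $q$-wall, or if $x\in\{0,1\}$, there is $x'\in[0,1]\setminus\{x\}$ with $q\xi_q(x')\equiv\pm q\xi_q(x)\pmod 2$ and $w_q(x')\ge w_q(x)$.
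\end{itemize}
We shall also use that
\begin{equation}\label{eq:mono}
f_q-f_p\ \text{ is strictly decreasing on $[0,1]$ when }q<p.
\end{equation}

\smallskip\noindent\emph{Step 1: location of the maxima.}
Let $m_q$ be the maximum of $w_q$ on $[0,1]$, and let $Z_q$ be the set where it is attained. By \eqref{eq:mono}, if $q<p$ then every point of $Z_q$ is less than or equal to every point of $Z_p$. By (P), the convex hull of $Z_q$ contains a $q$-wall $b_q$. So $b_q$ is non-decreasing, with some limit $x_\infty$.

The integer $j_q=q\xi_q(b_q)$ equals $qb_q+O(1/q)$. Hence
\begin{equation}\label{eq:jq}
j_{q+2}-j_q-2x_\infty=q(b_{q+2}-b_q)+o(1).
\end{equation}
Since $\sum(b_{q+2}-b_q)<\infty$, the right side has lower limit $0$. Therefore $2x_\infty\in\Z$. The left side of \eqref{eq:jq} is then an integer, and it is non-negative for large $q$.

So the sequence $qx_\infty-j_q\in\frac12\Z$ is eventually non-increasing. It is bounded below by $-O(1/q)$, so it is eventually equal to a constant $c\ge0$.

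If $c=0$, then $qx_\infty\in\Z$ for odd $q$, so $x_\infty\in\{0,1\}$. In this case $b_q=x_\infty$ for large $q$, and then $Z_q=\{x_\infty\}$ for large $q$, contrary to (P). Thus $c>0$ and $x_\infty\in\{\frac12,1\}$. Choose $y_q\in Z_q$. Since $b_{q-2}\le y_q\le b_{q+2}$, we have
\[
y_q=x_\infty-c/q+O(q^{-2}).
\]

\smallskip\noindent\emph{Step 2: the profile near $x_\infty$.}
Adding constants, we may assume that $\max w=0$ and $f_q(x_\infty)=0$. Then $m_q\to0$. Let $d=1$ if $x_\infty=\frac12$, and $d=2$ if $x_\infty=1$; this is the order of vanishing of $D-D(x_\infty)$ at $x_\infty$. Since $\lambda_q^2$ is a positive multiple of $q^{-2}$ up to $O(q^{-4})$, there is $\kappa>0$ such that, as $q\to\infty$ and $t\to0^+$,
\[
f_q(x_\infty-t)\sim\kappa q^{-2}t^d,\qquad(f_q-f_{q+2})(x_\infty-t)\sim4\kappa q^{-3}t^d .
\]
The difference $m_q-m_{q+2}$ lies between the values of $f_q-f_{q+2}$ at $y_{q+2}$ and at $y_q$. Summing over odd indices, we get
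\[
m_q\sim\frac{2\kappa c^d}{d+2}\,q^{-d-2}.
\]
Now $w_q(y_p)=m_p+(f_q-f_p)(y_p)$. Therefore, if $q\to\infty$ and $cq/p\to Y>0$, then
\begin{equation}\label{eq:profile}
\kappa^{-1}q^{d+2}\,w_q(y_p)\longrightarrow\Pi(Y):=Y^d-\frac{d}{d+2}\,\frac{Y^{d+2}}{c^2}.
\end{equation}

\smallskip\noindent\emph{Step 3: the profile is not symmetric.}
We have $\Pi'(c)=0$ and $\Pi'''(c)<0$. So we can fix $0<\eta'<\eta<\min(c,\frac12)$ with $\Pi(c+\eta')<\Pi(c-\eta)$. Let $q\to\infty$, and choose $p'<q<p$ with $cq/p\to c-\eta$ and $cq/p'\to c+\eta'$.

Write $w_q=w_p+(f_q-f_p)$. By \eqref{eq:mono}, $w_q<w_q(y_p)$ on $(y_p,1]$. In the same way, $w_q\le w_q(y_{p'})$ on $[0,y_{p'}]$. By \eqref{eq:profile}, $w_q(y_{p'})<w_q(y_p)$ for large $q$.

The function $q\xi_q-j_q$ takes the values $-\eta'+o(1)$ at $y_{p'}$ and $\eta+o(1)$ at $y_p$. In particular, $y_p$ is not a $q$-wall. The point $x'$ given by (P) for $x=y_p$ must lie in $(y_{p'},y_p)$. But no point of this interval satisfies the congruence in (P), because $\eta'<\eta<\frac12$. This is a contradiction.
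\end{proof}

\section{Polygons with many sides}\label{sec:large}

Let $u=\log(d\psi/dx)$, regarded as a function of the Lazutkin parameter. Then $u\in W^{2,1}$ if $h\in W^{4,1}$, and the arc length element is $ce^{-2u}dx$.

For an arbitrary real $u\in W^{2,1}(\T)$, let $\psi_u$ be a primitive of $e^u$, and define
\begin{gather*}
G_u(X,Y)=\int_X^Ye^{-2u}\,dy-\Big|\int_X^Ye^{-2u+i\psi_u}\,dy\Big|,\\
W_q(x;u)=\min\Big\{\sum_{j=0}^{q-1}G_u(X_j,X_{j+1}):\ x=X_0\le\dots\le X_q=x+2\pi\Big\}.
\end{gather*}
For a table, $L_q=|\partial\Om|-cW_q$, and so $\Delta_q=c\osc W_q$.

An action of this type, with an arbitrary input $u$, is used in \cite[Section 2]{OAI2} to prove that $C^\infty$ tables with a caustic collar are analytic. We work at much lower regularity and use a variational comparison. The results are analogous to the relation between the gaps of Hill's operator and the smoothness of its potential \cite{MO}.

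For $f\in L^1(\T)$ put
\[
\B_q(f)=\sum_{m\ge1}\frac1{m^3}\Big(\sum_{l\in\Z}\frac{|\hat f(l)|^2}{1+(mq-l)^2}\Big)^{1/2}.
\]
As a function of the sequence $|\hat f|$, the sequence $(\B_q)_{q\ge1}$ is monotone and subadditive. This map is bounded on $\ell^\infty$ and, by Minkowski's inequality, on $\ell^2$. Moreover,
\begin{equation}\label{eq:Bq}
\B_q(f)\le C\sup_{|l|\ge q/2}|\hat f(l)|+\frac Cq\Big(\sum_{|l|<q/2}|\hat f(l)|^2\Big)^{1/2},
\end{equation}
so $\B_q(f)\to0$ as $q\to\infty$.

The next two propositions are proved in Appendix \ref{app:tech}.

\begin{proposition}\label{prop:comp}
Let $u$ and $\tilde u$ have $W^{2,1}$ norms at most $A$. Put $v=u-\tilde u$ and
\[
O_q=\osc\big(W_q(\cdot\,;u)-W_q(\cdot\,;\tilde u)\big),\qquad\epsilon_q=\B_q(u'')+\B_q(\tilde u'')+q^{-1/2}.
\]
Then, for all $q$ large in terms of $A$,
\begin{align}
|\widehat{v''}(q)|&\le C_A\big(q^4O_q+\epsilon_q\B_q(v'')+q^{-1}\|v\|_{W^{2,1}}\big),\label{eq:low}\\
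q^4O_q&\le C_A\big(\B_q(v'')+q^{-1}\|v\|_{W^{2,1}}\big).\label{eq:up}
\end{align}
\end{proposition}

\begin{proposition}\label{prop:poly}
Fix $A,r>0$ and $0<\gamma<1$. If $u$ is a real trigonometric polynomial of degree at most $q^{1-\gamma}$ with $\|u\|_{W^{2,1}}\le A$, and $q$ is large in terms of $A$ and $\gamma$, then $\osc W_q(\cdot\,;u)\le C_{A,r,\gamma}\,q^{-r}$.
\end{proposition}

The second statement is close in spirit to the exponential bounds of \cite{MRT} for analytic tables.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $b(t)=\sup_{|l|\ge t}|\widehat{u''}(l)|$. By iteration, an inequality
\begin{equation}\label{eq:boot}
|\widehat{u''}(q)|\le o(1)\,b(q/2)+O(q^{-\sigma})
\end{equation}
implies $b(q)=O(q^{-\sigma})$.

First take $\tilde u=0$, for which $W_q$ is constant. Then $\epsilon_q\to0$, and \eqref{eq:low} and \eqref{eq:Bq} give \eqref{eq:boot} with $\sigma=1/2$. Inserting the resulting bound in \eqref{eq:Bq}, we get \eqref{eq:boot} with $\sigma=3/4$. In particular, $u\in H^2$.

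Suppose now that $b(q)=O(q^{-\sigma})$ for some $\sigma\ge3/4$. Put $\gamma=1/(4\sigma)$, and let $\tilde u$ be the Fourier sum of $u$ up to order $q^{1-\gamma}$. Then
\[
\|v\|_{H^2}=O\big(q^{-(1-\gamma)(\sigma-1/2)}\big)=O(q^{-\sigma+3/4}).
\]
By the hypothesis and Proposition \ref{prop:poly}, $O_q$ decays faster than any power of $q$. So \eqref{eq:low} and \eqref{eq:Bq} give \eqref{eq:boot} with $\sigma+1/4$ in place of $\sigma$. By induction $u$ is smooth, and so is $h$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We first prove the a priori estimate. Its proof uses upper limits taken jointly in the index and in the point, a device borrowed from the theory of viscosity solutions \cite{BP}.

\begin{lemma}\label{lem:apriori}
Let $\E_0$ be non-circular. Let $\Om_n$ be non-elliptic tables of class $C^n$ that converge to $\E_0$ in the Hausdorff distance and have integrable $1/q$-caustics for $q_0\le q\le n$. Let $\E_n$ be a nearest ellipse to $\Om_n$, and let $g_n=h_n-h_{\E_n}$. Then $\|g_n\|_{C^3}\le C\|g_n\|_{C^2}$ along a subsequence.
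\end{lemma}

\begin{proof}
Otherwise $\|g_n\|_{C^2}=o(\|g_n'''\|_{C^0})$. Since $g_n$ is periodic, it follows that $\|g_n\|_{C^2}=o(\|g_n^{(r+2)}\|_{C^0})$ for every $r\ge2$. So Lemma \ref{lem:top} applies for every $r\ge2$ and every $q\ge q_0$. Define
\[
m_r(\psi)=\limsup_{n\to\infty,\ \psi'\to\psi}\frac{|g_n^{(r+2)}(\psi')|}{\|g_n^{(r+2)}\|_{C^0}},\qquad
w_0(\psi)=\limsup_{r\to\infty,\ \psi'\to\psi}\frac{\log m_r(\psi')}r .
\]
These functions are upper semicontinuous. By compactness of $\T$, we have $\max m_r=1$ and $\max w_0=0$.

By \eqref{eq:top}, for each Poncelet $q$-gon and each of its vertices $\psi_i$,
\[
\dot\psi_i^{\,r}\,m_r(\psi_i)\le C_q\max_{j\ne i}\dot\psi_j^{\,r}\,m_r(\psi_j),
\]
with $C_q$ independent of $r$ and of the polygon. Take $r$-th roots and pass to the upper limit. We obtain
\[
w_0(\psi_i)+\log\dot\psi_i\le\max_{j\ne i}\big(w_0(\psi_j)+\log\dot\psi_j\big).
\]
Up to a term independent of $j$, $\log\dot\psi_j$ is the value of $\log(d\psi/dx)+f_q$ at the $j$-th vertex. Hence $w=w_0+\log(d\psi/dx)$ contradicts Proposition \ref{prop:max}.
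\end{proof}

\subsection{Proof of the Main Theorem}

By Theorem \ref{thm:reg}, a table as in (i) is $C^\infty$. So it suffices to treat (ii).

If no $N$ works, there is a sequence $\Om_n$ as in Lemma \ref{lem:apriori}. By Lemma \ref{lem:C2}, $\e_n=\|g_n\|_{C^2}$ tends to $0$. By Lemma \ref{lem:apriori} and the Arzel\`a--Ascoli theorem, a subsequence of $g_n/\e_n$ converges in $C^2$ to a function $g\ne0$. Since $g_n\perp\mathcal T_{\E_n}$, we have $g\perp\mathcal T_{\E_0}$.

By Lemma \ref{lem:var}, $g$ satisfies \eqref{eq:lin} for all $q\ge q_0$. So $g\in\mathcal T_{\E_0}$ by Proposition \ref{prop:lin}, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:stab}}

Put $g=h-h_\E$, $v=u-u_\E$ and $\|\Delta\|^2=\sum_{q\ge q_0}q^8\Delta_q^2$. Note that $\|g\|_{C^3}\le C\|g\|_{W^{4,1}}$, and that this norm tends to $0$ with $\e$.

We have $u=-\frac13\log(\rho/c)$ and $d/dx=(c/\rho)^{1/3}d/d\psi$. So $u$, $u'$ and $u''+\frac13c^{2/3}\rho^{-5/3}h^{(4)}$ are smooth functions of $c,h,h',h'',h'''$. The maps $x\mapsto\psi$ of $\Om$ and of $\E$ differ by $O(\|g\|_{C^2})$. Therefore
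\begin{equation}\label{eq:conv}
\|v\|_{C^1}+\big\|v''+\tfrac13c^{2/3}\rho^{-5/3}\,g^{(4)}\circ\psi\big\|_{L^\infty}\le C\|g\|_{C^3}.
\end{equation}
We apply Proposition \ref{prop:comp} with $\tilde u=u_\E$, for which $W_q$ is constant. Here $O_q=\Delta_q/c$ and $\epsilon_q\le C(\|g\|_{W^{4,1}}+q^{-1/2})$.

For the upper bound, use \eqref{eq:up} and the $\ell^2$ bound on $\B_q$ for large $q$, and Lemma \ref{lem:crude} for the remaining $q$. With \eqref{eq:conv}, this gives $\|\Delta\|\le C\|g\|_{H^4}$.

For the lower bound we may assume $\|\Delta\|<\infty$. Fix a large $N$. By \eqref{eq:low}, the bounded sequence $b=|\widehat{v''}|$ satisfies $b\le f+Tb$, where
\[
f_q=C\big(q^4\Delta_q+q^{-1}\|v\|_{W^{2,1}}\big),\qquad(Tb)_q=C\epsilon_q\B_q(v'')\qquad(q\ge N).
\]
For $0\le q<N$ we set $f_q=N^2\|v\|_{C^0}$ and $(Tb)_q=0$, and we extend both sequences evenly.

If $N$ is large and $\e$ is small, the monotone subadditive map $T$ has norm at most $\frac12$ on $\ell^\infty$ and on $\ell^2$. Iterating, we get $b\le\sum_{j\ge0}T^jf$. Hence $v''\in L^2$, and
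\[
\|v''\|_{L^2}\le C\|\Delta\|+CN^{-1/2}\|v''\|_{L^2}+C_N\|v\|_{C^1}.
\]
We absorb the middle term and use \eqref{eq:conv} to obtain
\begin{equation}\label{eq:garding}
\|g\|_{H^4}\le C\|\Delta\|+C\|g\|_{C^3}.
\end{equation}

It remains to show that $\|g\|_{C^3}\le C\|\Delta\|$ when $\e$ is small. Otherwise there are tables tending to $\E_0$ in $W^{4,1}$ with $\|\Delta\|=o(\|g_n\|_{C^3})$. By \eqref{eq:garding}, the functions $g_n/\|g_n\|_{C^3}$ are bounded in $H^4$. So a subsequence converges in $C^3$ to a non-zero function orthogonal to $\mathcal T_{\E_0}$. This contradicts Lemma \ref{lem:var} and Proposition \ref{prop:lin}. \qed

\appendix

\section{Estimates for large periods}\label{app:tech}

In this appendix $\|u\|_{W^{2,1}}\le A$, the number $q$ is large, and $\delta=2\pi/q$. The $O$-terms depend on $A$. Let $\chi$ be the $1$-periodic function equal to $-\frac18t^2(1-t)^2$ on $[0,1]$. Its Fourier coefficients are $3/(2\pi m)^4$ for $m\ne0$.

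For the curve $\int e^{-2u+i\psi_u}$, let $\vt(X,d)$ be the angle between the tangent at $X$ and the line through the points $X$ and $X+d$. It has the sign of $d$.

\begin{lemma}\label{lem:chord}
Let $d$ be small and $\mathfrak m=\int_X^{X+d}(1+|u''|)\,|dy|$. Then
\begin{align*}
\vt(X,d)&=\tfrac12e^{u(X)}d\,\big(1+O(|d|\mathfrak m)\big),\\
G_u(X,X+d)&=\frac{d^3}{24}+d^4\int_X^{X+d}\Big[\chi\Big(\frac{y-X}d\Big)u''+p_u\Big]dy+O(|d|^5\mathfrak m),
\end{align*}
where $p_u=c_1e^{2u}+c_2u'^2$ with absolute constants $c_1,c_2$. Both functions extend holomorphically to complex-valued $u$ and, if $u$ is holomorphic, to complex $X$ and $d$. The estimates persist as long as $u$, $u'$ and $\mathfrak m$ are bounded on the segment.
\end{lemma}

\begin{proof}
Put $U(t)=u(X+td)-u(X)$, $\kappa=de^{u(X)}$, $\Psi(t)=\int_0^te^U$, and
\[
I_0=\int_0^1e^{-2U}dt,\qquad I_\pm=\int_0^1e^{-2U\pm i\kappa\Psi}dt .
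\]
Then $\vt=\kappa\,\Theta$ and $G_u=d^3\mathcal G$, where
\[
\Theta=\frac{\log(I_+/I_-)}{2i\kappa},\qquad\mathcal G=\frac{I_0-\sqrt{I_+I_-}}{\kappa^2}.
\]
These are holomorphic functions of $(U,\kappa^2)$ near the origin of $C([0,1],\C)\times\C$. At $\kappa=0$ they equal $\bar\Psi=I_0^{-1}\int e^{-2U}\Psi$ and $\frac12\int e^{-2U}(\Psi-\bar\Psi)^2$. Expanding, we get
\begin{align*}
\Theta&=\tfrac12+\int_0^1(2-3t)\,U\,dt+O(|d|^2),\\
\mathcal G&=\tfrac1{24}+\int_0^1\chi''U\,dt+c_1\kappa^2+Q(U)+O(|d|^3),
\end{align*}
with a bounded quadratic form $Q$. Now $U(t)=u'(X)\,td+O(|d|\mathfrak m)$ and $\int_0^1(2-3t)t\,dt=0$. This gives the first formula.

For the second, note that $\int\chi''U=\int\chi U''$ and $Q(U)=c_2d^2u'(X)^2+O(|d|^2\mathfrak m)$. Finally, $p_u$ varies by $O(\mathfrak m)$ on the segment.
\end{proof}

A \emph{mesh} is a sequence $x=X_0<\dots<X_q=x+2\pi$, with steps $d_j=X_{j+1}-X_j$. Its \emph{phase} $\tau$ is the piecewise linear function with $\tau(X_j)=j$. Write $\tau=\tau_0+\eta$, where $\tau_0(y)=(y-x)/\delta$. Then $\eta(x)=\eta(x+2\pi)=0$, and $\eta'=1/d_j-1/\delta$ on the $j$-th cell. We call the mesh \emph{$B$-regular} if $|\eta'|\le B$.

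\begin{lemma}\label{lem:mesh}
There is $B=B(A)$ such that every minimizer in the definition of $W_q(x;u)$ is a $B$-regular mesh. Moreover, for every fixed $B$, a $B$-regular mesh satisfies
\begin{equation}\label{eq:action}
\delta^{-4}\Big(\sum_jG_u(X_j,X_{j+1})-\frac{\pi\delta^2}{12}\Big)-\int_\T p_u=J_u(\tau)+E(u,\tau),
\end{equation}
where
\[
J_u(\tau)=\frac18\int_\T\eta'^2+\int_\T\chi(\tau)u'' .
\]
The error satisfies $E(u,\tau)=O(1/q)$ and $E(u,\tau)-E(\tilde u,\tau)=O(\|u-\tilde u\|_{W^{2,1}}/q)$, with constants depending on $A$ and $B$.
\end{lemma}

\begin{proof}
The uniform mesh shows that $W_q=O(\delta^2)$. The function $G_u(X,X+d)$ is non-decreasing in $d$, and is comparable to $d^3$ for small $d$. So all steps of a minimizer are $O(\delta^{2/3})$. They are positive, by the strict triangle inequality.

At the interior vertices a minimizer obeys the reflection law
\begin{equation}\label{eq:refl}
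\vt(X_j,d_j)=-\vt(X_j,-d_{j-1}).
\end{equation}
Taking reciprocals and using Lemma \ref{lem:chord}, we get
\begin{equation}\label{eq:adiab}
1/d_j-1/d_{j-1}=O(\mathfrak m_j+\mathfrak m_{j-1}),
\end{equation}
where $\mathfrak m_j$ refers to the $j$-th cell. Since $\sum\mathfrak m_j=O(1)$, any two of the numbers $1/d_j$ differ by $O(1)$. As $1/\delta$ lies between the smallest and the largest of them, the mesh is regular.

For a regular mesh, $d_j=\delta+O(\delta^2)$. Hence
\[
\sum_j\frac{d_j^3}{24}=\frac{\pi\delta^2}{12}+\frac\delta8\sum_j(d_j-\delta)^2+O(\delta^5)=\frac{\pi\delta^2}{12}+\frac{\delta^4}8\int_\T\eta'^2+O(\delta^5).
\]
Summing the second formula of Lemma \ref{lem:chord} now gives \eqref{eq:action} with $E=O(1/q)$. This bound also holds for complex $u$ of norm at most $2A$, and $E$ is holomorphic in $u$. So the Lipschitz bound follows from Cauchy's estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
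For real $f\in L^1$ with zero mean, put
\[
\Lambda_qf(x)=\int_\T\chi(\tau_0)f=\frac3{(2\pi)^3}\sum_{m\ne0}\frac{\hat f(mq)}{m^4}\,e^{imqx}.
\]
Expand $\chi$ in its Fourier series. We have $\|e^{2\pi im\eta}-1\|_{H^1}\le C|m|\,\|\eta'\|_{L^2}$. Pairing this function with $e^{imqy}f\in H^{-1}$, we get
\begin{equation}\label{eq:pair}
\Big|\int_\T\chi(\tau)f-\Lambda_qf(x)\Big|\le C\|\eta'\|_{L^2}\,\B_q(f),
\end{equation}
with an absolute constant $C$.

Compare a minimizer for $u$ with the uniform mesh. By \eqref{eq:action} and \eqref{eq:pair},
\[
\|\eta'\|_{L^2}^2\le C\|\eta'\|_{L^2}\B_q(u'')+O(1/q).
\]
Hence $\|\eta'\|_{L^2}=O(\epsilon_q)$. The same holds for a minimizer for $\tilde u$.

The difference $W_q(x;u)-W_q(x;\tilde u)$ lies between the values of $\sum(G_u-G_{\tilde u})$ at these two minimizers. Evaluating both values by \eqref{eq:action} and \eqref{eq:pair}, we obtain
\begin{multline*}
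\delta^{-4}\big(W_q(x;u)-W_q(x;\tilde u)\big)\\
=\int_\T(p_u-p_{\tilde u})+\Lambda_qv''(x)+O\big(\epsilon_q\B_q(v'')+q^{-1}\|v\|_{W^{2,1}}\big).
\end{multline*}
Taking the $q$-th Fourier coefficient in $x$ gives \eqref{eq:low}. Since $\epsilon_q=O(1)$ and $|\Lambda_qv''|\le C\B_q(v'')$, we also get \eqref{eq:up}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
Let $M=q^{1-\gamma}$. By Taylor's formula and Bernstein's inequality, $u$ and $u'$ are bounded on the strip $|\im z|\le4/M$, and
\begin{equation}\label{eq:PP}
\int_\T\ \sup_{|z-y|\le4/M}|u''(z)|\,dy\le e^4\|u''\|_{L^1}.
\end{equation}

Let $|\im x|\le1/M$ and $|t-1/\delta|\le B'$, where the constant $B'$ is chosen below. Starting from $X_0=x$ and $d_0=1/t$, solve \eqref{eq:refl} step by step. By Lemma \ref{lem:chord} and Rouch\'e's theorem, each step has a unique solution with $|d_j-d_{j-1}|<|d_{j-1}|/2$. This solution is holomorphic in $(x,t)$ and satisfies \eqref{eq:adiab}.

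As long as $|1/d_j-t|$ stays bounded, the points $X_j$ stay within $O(1/q)=o(1/M)$ of $x+j\delta$. Then \eqref{eq:PP} bounds $\sum\mathfrak m_j$. By induction, for large $q$ we get $|1/d_j-t|\le C_0$ for all $j<q$, where $C_0$ depends only on $A$. Hence
\[
|X_q-x-q/t|\le2C_0\,q\delta^2 .
\]
On the circle $|t-1/\delta|=B'$ we have $|q/t-2\pi|\ge\frac12B'q\delta^2$. Take $B'>\max(4C_0,B)$. By Rouch\'e's theorem, there is a unique $t$ in the disc with $X_q=x+2\pi$, and it depends holomorphically on $x$. For real $x$, Lemma \ref{lem:mesh} shows that the resulting mesh is the minimizer.

Thus $W_q$ extends to a holomorphic function on $|\im x|<1/M$ which is $O(1)$. Its $n$-th derivative on $\R$ is therefore $O_n(M^n)$. On the other hand, $W_q-\min W_q$ vanishes at all vertices of a mesh that realizes $\min W_q$. Consecutive vertices are at most $2\delta$ apart. The remainder formula for interpolation at $n$ consecutive vertices gives
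\[
\osc W_q=O_n\big((\delta M)^n\big)=O_n(q^{-\gamma n})
\]
for every $n$.
\end{proof}

\section{Proof of Proposition \ref{prop:sharp}}\label{app:sharp}

Fix $A\ge1$, and let $N\to\infty$ through the primes. Here $C$ denotes absolute constants, and $O$-terms may depend on $A$. Let
\[
u=\kappa_N+AN^{-2}\cos Nx,
\]
where $\kappa_N=O(N^{-4})$ is chosen so that $\int_\T e^u=2\pi$. The function $\rho=e^{-3u}$ is $2\pi/N$-periodic in $\psi$. So it is the radius of curvature of a table with $c=1$, whose support function has the same period. We have
\[
\rho=1-3AN^{-2}\cos N\psi+O(N^{-4}),\qquad\|\rho\|_{C^2}=O(1).
\]
Hence $\|h-1\|_{C^0}=O(N^{-4})$, $h\to1$ in $H^s$, and $|\hat h(N)|\ge AN^{-4}$ for large $N$. The support function of an ellipse has no odd Fourier modes other than $\pm1$. Therefore
\begin{equation}\label{eq:far}
\inf_\E\|h-h_\E\|_{H^s}^2\ge A^2N^{2s-8}.
\end{equation}

By Lemma \ref{lem:crude}, $\Delta_q=O(N^{-4})$. So the terms with $q\le N^{4/5}$ contribute $o(N^{2s-8})$ to $\sum q^{2s}\Delta_q^2$. For $q>N^{4/5}$ we claim that, with $\B_q=\B_q(u'')$,
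\begin{equation}\label{eq:claim}
q^4\Delta_q\le C\min(\sqrt A,\B_q^2)+O(1/q).
\end{equation}

We first prove the bound by $\sqrt A$. Let $\tau_*$ be the phase of a mesh that realizes $\min W_q$. Given $x$, let $\sigma$ be the periodic tent function centred at $x$, of height $1$ and half-width $A^{-1/2}$. Choose $t\in[-1,1]$ with $\tau_*(x)+t\in\Z$. Either sign of $t$ is available, so we can arrange that $t\int(\tau_*'-1/\delta)\sigma'\le0$. Replacing $\tau_*$ by $\tau_*+t\sigma$ then increases $J_u$ by at most $C\sqrt A$.

The points where $\tau_*+t\sigma$ is an integer form a regular mesh through $x$. Up to an additive integer, its phase is the piecewise linear interpolant of $\tau_*+t\sigma$. Interpolation does not increase the first term of $J_u$, and it changes the second by $O(1/q)$. So \eqref{eq:action} gives $q^4\Delta_q\le C\sqrt A+O(1/q)$.

This proves \eqref{eq:claim} for $q=N$, because $\B_N\ge A/2$. If $q\ne N$, then $\Lambda_qu''=0$, because $N$ is prime. So $J_u=0$ on uniform meshes, while $J_u\ge-C\B_q^2$ on all meshes by \eqref{eq:pair}. This proves \eqref{eq:claim}.

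The error term in \eqref{eq:claim} contributes $o(N^{2s-8})$ to the sum. For the main term we use
\[
\min(\sqrt A,\B_q^2)^2\le A^{11/16}\B_q^{5/4},\qquad\B_q\le CA\sum_{m\ge1}\frac{m^{-3}}{1+|mq-N|}.
\]
Also $(q/N)^{2s-8}\le\max(1,N/q)^2$. Separating the ranges $mq\ge N/2$ and $mq<N/2$, we find
\[
\sum_{q>N^{4/5}}\frac{\max(1,N/q)^2}{(1+|mq-N|)^{5/4}}\le Cm^2 .
\]
Since $\sum m^{-3+8/5}<\infty$, Minkowski's inequality in weighted $\ell^{5/4}$ gives
\[
\sum_{q\ge3}q^{2s}\Delta_q^2\le\big(CA^{31/16}+o(1)\big)N^{2s-8}.
\]
Compare this with \eqref{eq:far}. Letting $A\to\infty$, and choosing $N$ large enough for each $A$, we obtain the required sequence. \qed

\end{document}
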